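# Stability Threshold and Blow-up near Solitary Waves for a Generalized Derivative Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the derivative nonlinear Schrödinger equation with nonlinearity $|u|^{2\sigma}u_x$ on the line. We prove the classification of stable and unstable solitary waves found by Liu, Simpson and Sulem, without numerical input and without assumptions on the Cauchy problem. We then show that, for every $\sigma>1$ close to $1$, there are finite energy solutions that blow up in finite time. They are asymptotically self-similar, and their initial data approach the unstable solitary waves in $H^1$ as $\sigma\downarrow1$.

## 1. Introduction

The generalized derivative nonlinear Schrödinger (gDNLS) equation is
$$iu_t+u_{xx}+i|u|^{2\sigma}u_x=0,\qquad x\in\mathbb R,\quad\sigma>0.\tag{1.1}$$
For $\sigma=1$ it is a gauged form of the integrable DNLS model of Alfvén waves. For $\sigma>1$ it is $L^2$-supercritical. If $\omega>0$ and $z=c/(2\sqrt\omega)\in(-1,1)$, it has the solitary wave $e^{i\omega t}\phi_{\omega,c}(x-ct)$, where
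$$\phi_{\omega,c}=\varphi\exp\Big(\frac{icx}2-\frac{i}{2\sigma+2}\int_0^x\varphi^{2\sigma}\Big),\qquad \varphi^{2\sigma}=\frac{2(\sigma+1)\sqrt\omega\,(1-z^2)}{\cosh\big(2\sigma\sqrt{\omega(1-z^2)}\,x\big)-z}.\tag{1.2}$$
The limit $z\to1$ gives algebraically decaying waves. We write $\phi_*$ for the one with $\sigma=\omega=1$, so that $|\phi_*|^2=8/(1+4x^2)$.

**Definition.** Let $\operatorname{dist}_X(u,\phi)=\inf_{\vartheta,y}\|u-e^{i\vartheta}\phi(\cdot-y)\|_X$. The wave $\phi$ is *orbitally stable* if, for every $\eta>0$, all solutions with $\operatorname{dist}_{H^1}(u(0),\phi)$ small enough are global and satisfy $\operatorname{dist}_{H^1}(u(t),\phi)<\eta$ for $t\ge0$. Otherwise it is *unstable*.

For $\sigma=1$, stability was proved by Colin and Ohta [5], and for $\phi_*$ by Shen, Wu and Yang [19]. Liu, Simpson and Sulem [12] found stability for $\sigma<1$, instability for $\sigma\ge2$, and a threshold $z_0$ for $1<\sigma<2$. Their results assume a local flow. For $\sigma<2$, $\sigma\ne1$, they also rest on numerical evaluation of a function $F(z;\sigma)$. Later work treated the threshold wave [6, 9, 16] and the endpoint $z=1$ [8, 11].

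None of this shows whether singularities can form. Solutions in $H^1$ are global for $\sigma=1$, by Bahouri and Perelman [1], and for $\sqrt3/2<\sigma<1$, by Pineau and Taylor [18]. For $\sigma>1$, simulations in [12, 13] suggest self-similar blow-up, and Cher, Simpson and Sulem [4] studied the expected profile formally and numerically. Blow-up is known for DNLS on a half-line with a Dirichlet condition [20]. To our knowledge, no finite energy blow-up solution of (1.1) on the line has been constructed for any $\sigma$.

### 1.1. Main Results

Throughout, $\beta=1/\sigma$ and $\varepsilon=1-\beta$. Solutions are understood as in Section 1.3.

**Theorem 1.1.** *Let $\omega>0$ and $-1<z<1$.*

1. *For $0<\sigma\le1$, the wave $\phi_{\omega,c}$ is orbitally stable.*
2. *For $1<\sigma<2$, the equation*
$$\int_0^\infty\frac{(\cosh y-z)^{1-\beta}}{\cosh y+1}\,dy=2\varepsilon\int_0^\infty(\cosh y-z)^{-\beta}\,dy\tag{1.3}$$
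*has exactly one root $z_0\in(-1,1)$. The wave is stable for $z<z_0$ and unstable for $z\ge z_0$. As $\sigma\downarrow1$, $\;2-2z_0\sim4\pi^2(\sigma-1)^2$.*
3. *For $\sigma\ge2$, the wave is unstable.*

The new parts of this theorem are the sign analysis of $F$, the asymptotics of $z_0$, and the treatment of weak solutions for $\sigma<1$. The rest is taken from [5, 9, 10, 12].

Our principal results concern singularities. For $h>0$, set
$$\gamma=\frac\beta2+\frac ih,\qquad T=\frac1{2h},\qquad\lambda(t)=\sqrt{1-2ht}.$$
The function $U=\lambda^{-\gamma}Q(x/\lambda)$ solves (1.1) for $t<T$ exactly when
$$Q''+i\big(hy+|Q|^{2\sigma}\big)Q'+ih\gamma Q=0.\tag{1.4}$$

**Theorem 1.2.** *There is $\sigma_1>1$ such that, for $1<\sigma<\sigma_1$, equation (1.4) has, for some $h>0$, a smooth nowhere vanishing solution with $Q'\in L^2$ and $|Q|\sim A_\pm|y|^{-\beta/2}$ as $y\to\pm\infty$. Let $y_0$ be the maximum point of $|Q|$. As $\sigma\downarrow1$,*
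$$h\sim\frac{32\pi^3}{3}\,\frac{(\sigma-1)^3}{|\log(\sigma-1)|},\qquad 2+hy_0\sim4\pi^2(\sigma-1)^2,\qquad A_-^2\sim4\pi(\sigma-1).$$

The profile has infinite mass, but it is attained by solutions in the energy space.

**Theorem 1.3.** *Let $1<\sigma<\sigma_1$.*

1. *There is a solution $u\in C([0,T);H^2)$ of (1.1) such that $\lambda^\gamma u(t,\lambda\,\cdot)\to Q$ in $\dot H^1$ as $t\uparrow T$. In particular,*
$$\|u_x(t)\|_{L^2}\sim\|Q'\|_{L^2}\,\big(2h(T-t)\big)^{-\frac{\sigma+1}{4\sigma}}.$$
*Its initial datum is close to all the unstable waves of frequency one:*
$$\sup_{2z_0\le c\le2}\operatorname{dist}_{H^1}\big(u(0),\phi_{1,c}\big)\to0\qquad\text{as }\sigma\downarrow1.$$
2. *For fixed $\sigma$, every wave (1.2), stable or not, is the $L^2$-limit of $H^2$ data whose solutions blow up in arbitrarily short time.*

Thus the global existence theorem of [1] is sharp in the exponent. Part 2 contrasts with the $L^2$-stability of solitary waves at $\sigma=1$ [21].

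### 1.2. Outline

Section 2 collects known results and identities. Sections 3 and 4 prove Theorem 1.1.

In Section 5 we shoot from both infinities and match by a degree argument. The division into regions, and the use of mass and momentum balances, follow the formal analysis of [4]. For the slightly supercritical NLS equation, blow-up and profiles were constructed in [15] and [2].

In Section 6 we solve backward from the blow-up time, an idea going back to Merle [14] and Bourgain and Wang [3]. No spectral information about $Q$ is needed.

### 1.3. Remarks on Well Posedness

We use the following results of Hayashi and Ozawa [10].

- For $\sigma\ge1$, (1.1) is locally well posed in $H^1$, with conservation laws.
- For $\sigma\ge1/2$, it is locally well posed in $H^2$, with an existence time depending only on the norm. Uniqueness holds in $L^\infty_tH^{3/2}$.
- For $0<\sigma<1$, each $H^1$ datum has a global solution in $(C_w\cap L^\infty)(\mathbb R;H^1)$ whose energy never exceeds its initial value.

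For $\sigma<1$, Theorem 1.1 applies to *every* solution with the last two properties, so uniqueness is not needed.

## 2. Problem Setup

The energy, mass and momentum are
$$E=\frac12\int|u_x|^2+\frac1{2\sigma+2}\operatorname{Im}\int|u|^{2\sigma}\bar uu_x,\qquad M=\frac12\int|u|^2,\qquad P=-\frac12\operatorname{Im}\int\bar uu_x.$$
The wave $\phi=\phi_{\omega,c}$ is a critical point of $\mathcal S=E+\omega M+cP$. Let $d(\omega,c)=\mathcal S(\phi)$, and let $H_\phi$ be the linearization of $\mathcal S'$ at $\phi$. With $D=\cosh y-z$, define
$$I=\int_0^\infty D^{-\beta}dy,\qquad J=\int_0^\infty(1-z\cosh y)D^{-\beta-1}dy,\qquad F=(\sigma-1)^2I^2-J^2.$$

**Theorem 2.1** ([12]; part (c) is from [9]).

(a) *$H_\phi$ has one negative direction and kernel $\operatorname{span}\{i\phi,\phi_x\}$. It is $H^1$-coercive on a complement of these three directions. For $0<\sigma<2$, $\det d''$ has the sign of $F$.*

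(b) *Given a local flow, $\phi$ is stable if $F<0$. It is unstable if $F>0$ or $\sigma\ge2$.*

(c) *For $1<\sigma<2$, the wave at the zero $z_0$ of $F$ is unstable.*

For a nonvanishing solution of (1.4), write
$$Y=hy,\quad\rho=|Q|^2,\quad n=\rho^\sigma,\quad\nu=\frac n{\sigma+1},\quad\frac{Q'}Q=a+iv,\quad s=v+\frac Y2,$$
and define
$$\Phi=\rho(2s+\nu),\qquad\Pi=\rho(a^2+v^2-1),\qquad\Psi=(Y+n)|Q'|^2+\rho(2v+\beta ha),$$
$$\mathcal E=\Pi+\frac Y2\Phi=\rho\Big(a^2+s^2-1+\frac{Y^2}4+\frac{Y\nu}2\Big).\tag{2.1}$$
The following identities are verified in the Appendix:
$$\Phi'=\varepsilon h\rho,\qquad\Pi'=-\beta h\rho v,\qquad\mathcal E'=h\rho\Big(\varepsilon s+\frac{Y+\nu}2\Big),\tag{2.2}$$
$$\Psi'=\big((1+\beta)h+n'\big)|Q'|^2,\tag{2.3}$$
$$(\rho^{1-\sigma}a)'=\frac\sigma{\sigma+1}\rho v-2(\sigma-1)\rho^{1-\sigma}a^2+\rho^{-\sigma}(s\Phi-\mathcal E).\tag{2.4}$$

## 3. Analysis of the Hessian Matrix

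**Lemma 3.1.** *For $0<\sigma\le1$, $F<0$ on $(-1,1)$. For $1<\sigma<2$, $F$ has exactly one zero $z_0$, determined by (1.3), and $F'(z_0)>0$. As $\sigma\downarrow1$, $\;1-z_0\sim2\pi^2(\sigma-1)^2$.*

*Proof.* Let
$$I_1=\int_0^\infty\frac{D^{-\beta}}{\cosh y+1}\,dy,\qquad G=\sigma\int_0^\infty\frac{D^{1-\beta}}{\cosh y+1}\,dy=\sigma I-\sigma(1+z)I_1>0.$$
Integrating the derivative of $\tanh(y/2)D^{-\beta}$ gives $\sigma I_1=\int_0^\infty(\cosh y-1)D^{-\beta-1}dy$. Since $1-z\cosh y=D-(1+z)(\cosh y-1)$, we obtain $J=G-(\sigma-1)I$. Hence
$$F=G\,\big(2(\sigma-1)I-G\big).$$
This is negative for $\sigma\le1$.

For $1<\sigma<2$, the second factor has $z$-derivative $(\sigma-1)(2I'+I_1)>0$. At $z=-1$ it equals $(\sigma-2)I<0$. It tends to $+\infty$ as $z\to1$, because $I$ diverges and $G$ does not. So it has exactly one zero, and that zero is simple.

As $\sigma\downarrow1$, $G\to1$ uniformly in $z$. Thus $I(z_0)\sim1/(2\sigma-2)$ and $z_0\to1$. Put $\delta^2=(1-z_0)/2$ and substitute $\sinh(y/2)=\delta t$:
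$$I(z_0)=2^{1-\beta}\delta^{1-2\beta}\int_0^\infty\frac{dt}{(1+t^2)^\beta\sqrt{1+\delta^2t^2}}\sim\frac\pi2\,\delta^{1-2\beta}.$$
Since $\varepsilon\log\varepsilon\to0$, this gives $\delta\sim\pi(\sigma-1)$. ∎

## 4. Orbital Stability and Instability

*Proof of Theorem 1.1.* For $\sigma\ge1$, combine Lemma 3.1, Theorem 2.1 and the local theory of [10]. Now let $\sigma<1$.

*Conservation laws.* A weak solution satisfies $u_t=iu_{xx}-|u|^{2\sigma}u_x$, with the last term in $L^\infty_tL^2$. Hence $u\in C_tL^2$. Differentiate $M$ and $P$ along a frequency truncation of $u$, and then remove the truncation. The limits are $-\langle u,|u|^{2\sigma}u_x\rangle=0$ and $-\langle iu_x,|u|^{2\sigma}u_x\rangle=0$, in the real $L^2$ pairing. So $M$ and $P$ are conserved.

*Coercivity.* We have
$$\mathcal S'(\phi+w)-H_\phi w=-i\big(|\phi+w|^{2\sigma}-|\phi|^{2\sigma}\big)w_x-i\big(|\phi+w|^{2\sigma}-|\phi|^{2\sigma}-2\sigma|\phi|^{2\sigma-2}\operatorname{Re}\bar\phi w\big)\phi_x.$$
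The equation for $\phi$ gives $|\phi_x|=\sqrt\omega|\phi|$. Treating $|w|\le|\phi|/2$ and $|w|>|\phi|/2$ separately, we see that the last term is $O(|w|^2+|w|^{1+2\sigma})$. Therefore
$$\mathcal S(\phi+w)=\mathcal S(\phi)+\tfrac12\langle H_\phi w,w\rangle+o(\|w\|_{H^1}^2).$$

By Lemma 3.1, $\det d''<0$. Theorem 2.1(a) and the linear theory of [7, §3] then show that $H_\phi$ is coercive on vectors orthogonal to its kernel and annihilated by $M'(\phi)$ and $P'(\phi)$. Choosing the phase and translation that minimize the $H^1$ distance, we obtain $r>0$ such that
$$\operatorname{dist}_{H^1}(u,\phi)^2\lesssim\mathcal S(u)-\mathcal S(\phi)+C|M(u)-M(\phi)|^2+C|P(u)-P(\phi)|^2\tag{4.1}$$
whenever $\operatorname{dist}_{H^1}(u,\phi)\le r$.

*Continuity argument.* Suppose that $u_j\to\phi$ in $L^2$ and $\limsup E(u_j)\le E(\phi)$. The nonlinear part of $E$ is $O(\|u\|_2^{1+\sigma}\|u_x\|_2^{1+\sigma})$, so $u_j$ is bounded in $H^1$. That part of $E$ therefore converges, and $u_j\to\phi$ strongly in $H^1$.

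Consequently, for some $r'>0$, (4.1) holds whenever $\operatorname{dist}_{L^2}(u,\phi)\le r'$ and $E(u)\le E(\phi)+r'$. Along a solution, the right side of (4.1) never exceeds its initial value, and the $L^2$ distance is continuous. Stability follows. ∎

## 5. Construction of the Blow-up Profile

Let $\sigma\downarrow1$, and put $\ell=\log(1/\varepsilon)$ and $L=\varepsilon^{-12}$. We construct solutions $Q_\pm$ of (1.4), starting at $\pm\infty$. They depend on $(\theta,\mu_-,\mu_+)$ in the closed unit ball $\mathcal B$ centered at $(4\pi,2\pi,2\pi)$. All estimates are uniform on $\mathcal B$. Set
$$h=\frac{4\mu_-^3\varepsilon^3}{3\ell},\qquad A_-^2=\theta\varepsilon.$$
For $Q_\pm$ we use the variable $r=\pm y$ and the functions
$$\kappa=|1-h^2r^2/4|^{1/2},\qquad k=\kappa+h^{1/3},\qquad S(r)=\int_{\min(r,2/h)}^{2/h}\kappa.$$
Let $r_+\in(-2/h,0)$ be the point where $\kappa=\mu_+\varepsilon$. Define $A_+$ and $r_-\in(0,2/h)$ by
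$$hA_\pm^2e^{2S(r_\pm)}=\varepsilon^3\ell^{-2}.\tag{5.1}$$
Then $A_+\le e^{-1/h}$ and $2S(r_-)\sim\ell$. Since $S\sim2\kappa^3/(3h)$ when $hS\to0$, the points $y_\pm=\pm r_\pm$ satisfy
$$\kappa_\pm:=\kappa(r_\pm)\sim\mu_\pm\varepsilon,\qquad 2+hy_\pm\sim\mu_\pm^2\varepsilon^2.\tag{5.2}$$

### 5.1. The Far Field

For holomorphic $g$, write $g^*(\xi)=\overline{g(\bar\xi)}$.

**Lemma 5.1.** *Equation (1.4) has solutions $Q_\pm=A_\pm r^{-\gamma}e^{g(r^2)}$ on $r\ge L$ that depend continuously on the parameters. Here $g=g_\pm$ is holomorphic in $\operatorname{Re}\xi>L^2/2$. With $p=2\xi g'$, it satisfies $|g|+|p|\le6h^{-3}|\xi|^{-1}$.*

*Proof.* We have $Q_r/Q=(p-\gamma)/r$, and (1.4) becomes
$$2p'+ihp=-\mathcal N/\xi,\qquad\mathcal N=(p-\gamma)\big(p-\gamma-1\pm iA_\pm^{2\sigma}e^{\sigma(g+g^*)}\big).$$
It suffices to solve
$$p(\xi)=\frac i2\int_0^\infty e^{-h\tau/2}\,\frac{\mathcal N(\xi+i\tau)}{\xi+i\tau}\,d\tau,\qquad g(\xi)=-\frac12\int_1^\infty p(t\xi)\frac{dt}t.$$
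Use the norm $\|p\|=\sup|\xi p|$ on the half-plane. Note that $|\xi|/|\xi+i\tau|\le1+2\tau/L^2$ and $L\ge h^{-3}$. On the ball $\|p\|\le4h^{-3}$ we have $|\mathcal N|\le2h^{-2}$, so the map preserves this ball. Its Lipschitz constant is $O(h^{-2}L^{-2})$, so it is a contraction. ∎

### 5.2. The Linear Region

**Lemma 5.2.** *$Q_\pm$ extends without zeros to $r_\pm\le r\le L$. On this interval,*
$$\rho=o(1),\qquad|Q'|\lesssim(1+|Y|)|Q|,\qquad\int(\rho+|Q'|^2)\,dr\lesssim\varepsilon\ell.$$
*At $y_\pm$,*
$$\rho\asymp\varepsilon^2\ell^{-2},\qquad a\sim\mp\mu_\pm\varepsilon,\qquad\Phi=\pm hA_\pm^2+o(\varepsilon h),\qquad|\mathcal E|\lesssim\varepsilon h\ell^{-4/3}.\tag{5.3}$$

*Proof.* The function $\psi=Q\exp\big(\frac i2\int^y(Y+n)\big)$ satisfies
$$\psi_{rr}=\Big(1-\frac{h^2r^2}4+q\Big)\psi,\qquad q=\frac i2(\varepsilon h+n_y)-\frac{Yn}2-\frac{n^2}4.$$

*The comparison solution.* Consider this equation with $q=0$. Let $\zeta$ solve $\zeta\zeta'^2=1-h^2r^2/4$ with $\zeta(2/h)=0$ and $\zeta'<0$. Olver's turning point theorem [17, Ch. 11, Theorem 3.1] gives a solution
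$$W\approx\sqrt\pi\,|\zeta'|^{-1/2}(\mathrm{Bi}+i\,\mathrm{Ai})(\zeta).$$
The relative error, in $W$ and its derivative, is bounded by a constant times $h$ times the variation of the error-control function. That variation is $O(1)$ on $r\ge0$ and $O(\varepsilon^{-3})$ on $r\ge r_+$. So the error is $O(1/\ell)$.

Normalize $W$ by $\operatorname{Im}\bar WW'=1$. The Airy asymptotics give
$$|W|^2\asymp k^{-1}e^{2S},\qquad|W'|\lesssim k|W|,$$
$$\frac{W'}W(r_\pm)\sim-\kappa_\pm,\qquad\frac{W'}W(L)\sim\frac{ihL}2,\qquad|W(L)|^2\sim\frac2{hL}.$$
For $r_\pm\le r\le r'\le L$ we also have
$$\Big|\int_r^{r'}W^{-2}\Big|\lesssim e^{-2S(r')},\qquad\int_{r_\pm}^{2/h}ke^{2S}\lesssim e^{2S(r_\pm)}.\tag{5.4}$$
Indeed, beyond $2/h$ we use $(\bar W/W)'=-2iW^{-2}$. Below $2/h$ we have $k\lesssim-S'$, except in a layer of width $h^{-1/3}$, where $S$ and $\int k$ are bounded.

*Perturbation.* Write $\psi=Wb$ and $B=|b(L)|$. Lemma 5.1 and $L^\varepsilon\to1$ give
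$$B^2\sim hA_\pm^2/2\lesssim\varepsilon h,\qquad(W^2b')(L)=o(B).$$
Suppose that $|b|\le2B$ and $|b'|\le kB$ on $[r,L]$. Integrating $(W^2b')'=qW^2b$ and using (5.4), we get
$$|b(r)-b(L)|+\frac{|b'(r)|}{k(r)}\lesssim o(B)+B\int_r^L\frac{|q|}k.$$
Under the same assumption, (5.1) gives $\rho\lesssim B^2e^{2S}/k=o(k^2)$ and $\rho=o(1)$. Also $|n_y|\lesssim B^2e^{2S}$. Thus
$$|q|\lesssim\varepsilon h+(1+|Y|)B^2e^{2S}/k.$$
Both $\int_{r_\pm}^Lk^{-1}$ and $\int_{2/h}^L(1+|Y|)k^{-2}$ are $O(\ell/h)$. Using $k^3\ge h$ and (5.4) below $2/h$, we find
$$\int_r^L\frac{|q|}k\lesssim\varepsilon\ell+\frac{B^2\ell}h+\frac{B^2e^{2S(r_\pm)}}h\lesssim\varepsilon\ell+\frac1\ell.$$
By continuity, $|b|\sim B$ and $b'/b=o(k)$ on all of $[r_\pm,L]$. Hence $\rho\asymp B^2e^{2S}/k$ and $|a|+|s|\lesssim k$. This proves the pointwise bounds and the first two statements of (5.3).

*Integrals.* By (5.4) and (5.1),
$$\int_{r_\pm}^{2/h}\rho\lesssim h^{-2/3}\varepsilon^3\ell^{-2}\lesssim\varepsilon\ell^{-4/3},\qquad\int_{2/h}^L\rho\lesssim\varepsilon\ell.$$
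At $r=L$, we have $\Phi\sim\pm hA_\pm^2$. At $r=2/h$, (2.1) gives $|\mathcal E|\lesssim B^2h^{1/3}$. Integrating (2.2) from these two points completes (5.3).

For $r\le3/h$ we have $|Q'|^2\lesssim\rho$. On $[3/h,L]$ we have $|n'|\lesssim\varepsilon h$, and $|\Psi|\lesssim B^2$ at both ends. So (2.3) gives $\int_{3/h}^L|Q'|^2\lesssim\varepsilon$. ∎

### 5.3. The Core and Proof of Theorem 1.2

**Lemma 5.3.** *Continue $Q_\pm$ past $y_\pm$. Then $\rho$ has a first critical point $\eta_\pm$, which depends continuously on the parameters. At this point $\rho\to8$ and $2+h\eta_\pm\sim\mu_\pm^2\varepsilon^2$. On the interval $\mathcal J$ between $y_\pm$ and $\eta_\pm$,*
$$\int_{\mathcal J}\rho\to2\pi,\qquad\int_{\mathcal J}\rho v=2(\pi-\mu_\pm)\varepsilon+o(\varepsilon).$$

*Proof.* Continue the solution as long as
$$\rho\le1,\qquad|y-y_\pm|\le\ell^{1/6}/\varepsilon,\qquad|s|\le1,\qquad\mp a\ge\tfrac12\sqrt{\kappa_\pm^2+\nu}.$$
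On this range $\rho$ is monotone, $\rho^{\sigma-1}\to1$ uniformly, and $Y$ changes by $o(\varepsilon^2)$. Moreover,
$$\int\rho\,dy=\int\frac{d\rho}{2|a|}\lesssim\min\big(\sqrt\rho,\ \rho/\varepsilon\big).$$
By (2.2) and (5.3),
$$|\Phi|/\rho\lesssim\varepsilon^2\ell,\qquad|\mathcal E|/\rho\lesssim\varepsilon^2\ell^{-1/3}.\tag{5.5}$$
Insert $2s=\Phi/\rho-\nu$ into (2.1). This gives
$$a^2=(1+o(1))(\kappa_\pm^2+\nu)-\nu^2/4.\tag{5.6}$$
The distance traveled is therefore $\int d\rho/(2\rho|a|)\lesssim\varepsilon^{-1}\log\ell$. The last three conditions thus hold strictly, and the solution reaches $\rho=1$.

At that point $Y\to-2$, $v-1+\nu/2\to0$ and $a^2-\nu+\nu^2/4\to0$. These are the relations satisfied by $\phi_*$, which solves (1.4) with $\sigma=1$, $hy$ replaced by $-2$, and $ih\gamma$ replaced by $-1$. By continuous dependence, the solution converges to $\phi_*$ on bounded intervals around this point, up to phase and translation. It therefore reaches a nondegenerate maximum $\eta_\pm$ within a bounded distance. Nondegeneracy gives the continuity of $\eta_\pm$, and (5.5) persists up to $\eta_\pm$.

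By (5.6), the part of $\mathcal J$ where $\rho\le\delta$ contributes $O(\sqrt\delta+\varepsilon\ell)$ to both $\int\rho$ and $\int a^2$. Hence
$$\int_{\mathcal J}\rho\to\int_0^\infty\frac{8\,dx}{1+4x^2}=2\pi,\qquad\int_{\mathcal J}a^2\to\int_0^\infty\frac{16x^2\,dx}{(1+4x^2)^2}=\frac\pi2.$$

Now integrate (2.4) over $\mathcal J$. For either sign, the left side gives $-\mu_\pm\varepsilon+o(\varepsilon)$. Since $\int_{\mathcal J}|s|\lesssim1$, (5.5) bounds the last term by $C\varepsilon^2\ell+C\varepsilon\ell^{-1/3}\log\ell=o(\varepsilon)$. So
$$\frac{\sigma}{\sigma+1}\int_{\mathcal J}\rho v=(\pi-\mu_\pm)\varepsilon+o(\varepsilon).\qquad∎$$

*Proof of Theorem 1.2.* At $y_\pm$, (2.1) and (5.3) give $\Pi=\Phi+o(\varepsilon h)$. By (2.2) and Lemma 5.3, the values at the two maxima are, up to $o(1)$:

| | $(2+Y)/\varepsilon^2$ | $\Phi/(\varepsilon h)$ | $\Pi/(\varepsilon h)$ |
|---|---|---|---|
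| $Q_-$ at $\eta_-$ | $\mu_-^2$ | $2\pi-\theta$ | $2\mu_--2\pi-\theta$ |
| $Q_+$ at $\eta_+$ | $\mu_+^2$ | $-2\pi$ | $2\pi-2\mu_+$ |

Subtract the rows and divide the first entry by $\mu_-+\mu_+$. The result is a continuous map on $\mathcal B$ that converges uniformly to
$$(\mu_--\mu_+,\quad4\pi-\theta,\quad2\mu_-+2\mu_+-\theta-4\pi).$$
This affine map is invertible and vanishes at the center of $\mathcal B$. By Brouwer's theorem, the exact map has a zero, and this zero converges to $(4\pi,2\pi,2\pi)$.

At the zero, $\eta_-=\eta_+=:y_0$, and the two solutions have the same $\Phi$ and $\Pi$. Since $a=0$, both values of $\rho$ solve
$$\Big(\Phi-Y\rho-\frac{\rho^{\sigma+1}}{\sigma+1}\Big)^2=4\rho(\rho+\Pi).$$
The limiting equation $\rho^3(\rho-8)=0$ has a simple root at $8$. Hence the values of $\rho$ agree, and so do the values of $v$. After multiplying $Q_+$ by a constant phase, the two solutions join to a global one. Lemma 5.1 gives its behavior at infinity, and the limit of the zero gives the stated asymptotics. ∎

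We record two consequences. Lemmas 5.2 and 5.3, with $|Q'|^2\lesssim\rho$ in the core, show that for a suitable phase $\vartheta$,
$$\|Q-e^{i\vartheta}\phi_*(\cdot-y_0)\|_{H^1(-L,L)}\to0.\tag{5.7}$$
Also, using (1.4) for $|y|\le L$ and Cauchy's estimates for $|y|\ge L$, there is an absolute constant $C_0$ such that
$$L+h^{-1}+\|Q\|_{W^{3,\infty}}+\|Q'/Q\|_\infty\le K:=\varepsilon^{-C_0}.\tag{5.8}$$

## 6. Finite Time Blow-up

The letter $C$ denotes absolute constants. Let $N=\lceil K^{C_1}\rceil$, where $C_1$ is a large absolute constant. For a function $w(t,x)$, write $\tilde w(t,y)=\lambda^\gamma w(t,\lambda y)$.

### 6.1. Solving Backward from the Blow-up Time

**Lemma 6.1.** *Let $0\le t_0<T$, and let $u_a\in C^1([t_0,T);H^4)$ be nowhere zero. Put $\mathcal R=\partial_tu_a-i\partial_x^2u_a+|u_a|^{2\sigma}\partial_xu_a$, and suppose that*
$$\|\tilde u_a\|_{W^{3,\infty}}+\|\partial_y\tilde u_a/\tilde u_a\|_\infty\le K^2,\qquad\|\mathcal R\|_{H^2}\le2^{-N}\lambda^N.\tag{6.1}$$
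*Then (1.1) has a solution $u\in C([t_0,T);H^2)$ such that $w=u-u_a$ satisfies*
$$X:=\big(\|w\|_2^2+\lambda^4\|w_{xx}\|_2^2\big)^{1/2}\le\varepsilon\lambda^N.$$

*Proof.* Take $t_j\uparrow T$, and solve (1.1) backward from $u(t_j)=u_a(t_j)$. With $\mathcal V(\zeta)=|\zeta|^{2\sigma}$,
$$w_t=iw_{xx}-\mathcal V(u)w_x-\big(\mathcal V(u)-\mathcal V(u_a)\big)\partial_xu_a-\mathcal R.$$
As long as $X\le\lambda$, we have $\|\tilde w\|_{H^2}\lesssim1$, and we claim that
$$\|\mathcal V(\tilde u)-\mathcal V(\tilde u_a)\|_{H^2}\le K^C\|\tilde w\|_{H^2}.$$
Since $\mathcal V\in C^2$, the only delicate term is $\big(D^2\mathcal V(\tilde u)-D^2\mathcal V(\tilde u_a)\big)(\tilde u_a',\tilde u_a')$. It is controlled by $|\tilde u_a'|\le K^2|\tilde u_a|$ and the inequality
$$|D^2\mathcal V(\zeta+\zeta_1)-D^2\mathcal V(\zeta)|\,|\zeta|\lesssim|\zeta_1|(|\zeta|+|\zeta_1|)^{2\sigma-2}.$$

The transport term has a real coefficient, so it loses no derivative:
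$$\operatorname{Re}\int\partial_x^2\big(\mathcal V(u)w_x\big)\bar w_{xx}=\frac32\int\mathcal V(u)_x|w_{xx}|^2+\operatorname{Re}\int\mathcal V(u)_{xx}w_x\bar w_{xx}.$$
Friedrichs' mollifier lemma justifies this identity for $H^2$ solutions. In rescaled variables, $\mathcal V(\tilde u)_y$ is bounded by $K^C$ in $L^\infty$, and $\mathcal V(\tilde u)_{yy}$ is bounded by $K^C$ in $L^\infty+L^2$. Rescaling contributes a factor $\lambda^{-2}$, so
$$|(X^2)_t|\le K^C\lambda^{-2}X^2+CX\|\mathcal R\|_{H^2}.$$
Since $\lambda_t=-h/\lambda$, for $C_1$ large this gives
$$\frac{dX}{d\lambda}\le\frac N{2\lambda}X+CK2^{-N}\lambda^{N+1}.$$
Thus $X\le CK2^{-N}\lambda^N\le\varepsilon\lambda^N$. This improves the assumption $X\le\lambda$, so the solution $u^{(j)}$ exists on $[t_0,t_j]$.

For $j'>j$, the same estimate at the $L^2$ level gives $\|u^{(j)}-u^{(j')}\|_2\le\lambda(t_j)^{N/2}$ on $[t_0,t_j]$. The sequence therefore converges in $C_tH^1$ on compact subintervals. Its limit solves (1.1) and obeys the bound on $X$. By the uniqueness result in Section 1.3, the limit belongs to $C_tH^2$. ∎

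### 6.2. Truncation of the Self-Similar Solution

By Lemma 5.1, the functions $\mathbf a=U_x/U$ and $\mathbf n=|U|^{2\sigma}$ extend holomorphically to the region $|x|>L\lambda$, $|\arg(\pm x)|<\pi/6$. There they are bounded by $N/|x|$. For $u_a=Ue^f$, we have $\mathcal R=u_a(f_t-\mathcal G(f))$, where
$$\mathcal G(f)=i(f_{xx}+f_x^2+2\mathbf af_x)-\mathbf n\big[e^{\sigma(f+f^*)}(\mathbf a+f_x)-\mathbf a\big].$$
Given $f_0(x)$, define
$$f_{j+1}(t)=f_0-\int_t^T\mathcal G(f_j)\,dt'.\tag{6.2}$$
Fix a smooth function $0\le\chi\le1$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$.

**Lemma 6.2.** *Let $R=N^4$, $f_0=-\log(1+(x/R)^{2N})$ and $f=\chi\big(x/(4N^3\lambda)\big)f_N$. Then $u_a=Ue^f$ satisfies (6.1) on $[0,T)$. With $m=\min(1,|x/R|^{2N})$, we also have*
$$|e^f|\lesssim\min(1,|R/x|^{2N}),\qquad|\partial_x^jf|\lesssim(N^2/|x|)^jm\quad(1\le j\le3).\tag{6.3}$$

*Proof.* Put $\delta=1/(4N^2)$. For $0\le j\le N+2$, let
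$$\Omega_j(t)=\Big\{|x|>2N^3\lambda e^{j\delta},\quad|\arg(\pm x)|<\frac\pi{4N}-j\delta\Big\}.$$
These sets increase with $t$. In the variable $\log x$, the disc of radius $\delta$ about a point of $\Omega_{j+1}$ lies in $\Omega_j$. On this disc, $m$ and $|x|^{2j}$ vary by bounded factors. By Cauchy's estimate, each derivative therefore costs a factor $CN^2/|x|$.

In $\Omega_0$ we have $\operatorname{Re}(x/R)^{2N}\ge0$. Hence
$$\operatorname{Re}f_0\le0,\qquad|f_0|\le|x/R|^{2N},\qquad|xf_0'|\le2Nm,\qquad|\mathcal G(f_0)|\le CN^2m|x|^{-2}.$$
We claim that, for $1\le j\le N$,
$$|f_j-f_{j-1}|\le m\,(N^3\lambda/|x|)^{2j}\quad\text{in }\Omega_j.\tag{6.4}$$
The case $j=1$ follows from $T-t\le K\lambda^2$.

Assume (6.4) up to $j$. Then $|f_j-f_0|\le m/3$ in $\Omega_j$. So in $\Omega_{j+1}$ the exponential in $\mathcal G$ is bounded, and $|x\partial_xf_j|\le CN^2$. Consequently,
$$|\mathcal G(f_j)-\mathcal G(f_{j-1})|\le CN^4|x|^{-2}m\,(N^3\lambda/|x|)^{2j}\quad\text{in }\Omega_{j+1}.\tag{6.5}$$
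Integrating in time, and using $CKN^4\le N^6$, proves (6.4) for $j+1$.

The bounds (6.3) now follow from Cauchy's estimate. Since $f$ is supported in $|x|\ge4N^3\lambda$, they combine with (5.8) to give the first part of (6.1).

For the second part, $\partial_tf_N-\mathcal G(f_N)=\mathcal G(f_{N-1})-\mathcal G(f_N)$. By (6.5) and $m\le|x/R|^{2N}$, this is at most $CN^4|x|^{-2}(\lambda/N)^{2N}$. The errors due to $\chi$ are supported in $4N^3\lambda\le|x|\le8N^3\lambda$. On the discs about those points, $|f_N|\le2m\le2(9\lambda/N)^{2N}$. Allowing for the derivatives, we obtain
$$\|\mathcal R\|_{H^2}\le(N/\lambda)^C(9\lambda/N)^{2N}\le2^{-N}\lambda^N.\qquad∎$$

### 6.3. Proof of Theorem 1.3

*Part 1.* Let $u$ be given by Lemmas 6.1 and 6.2. Then $\tilde u-\tilde u_a\to0$ in $H^2$ as $t\uparrow T$. Also,
$$\partial_y(\tilde u_a-Q)=Q'(e^f-1)+Qe^f\lambda f_x,$$
where $f$ and $f_x$ are evaluated at $x=\lambda y$. This tends to zero in $L^2$, by (6.3) and dominated convergence. The blow-up statement follows.

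At $t=0$, we have $u=u_a+O_{H^2}(\varepsilon)$, and $u_a=Q$ on $[-L,L]$. By Lemma 5.1, (6.3) and $\log R\lesssim\ell$,
$$\|u_a(0)\|_{H^1(|x|>L)}^2\lesssim\varepsilon\int_L^\infty x^{-\beta}\min(1,R^2/x^2)\,dx\lesssim\varepsilon\ell.$$
Together with (5.7), this gives $\operatorname{dist}_{H^1}(u(0),\phi_*)\to0$.

Finally, $z_0\to1$ as $\sigma\downarrow1$. For $2z_0\le c\le2$, formula (1.2) gives $|\phi_{1,c}'|^2=|\phi_{1,c}|^2\lesssim(1+x^2)^{-\beta}$. By dominated convergence, $\phi_{1,c}\to\phi_*$ in $H^1$, uniformly on this range.

*Part 2.* Fix $\sigma$ and $\phi=\phi_{\omega,c}$. By Lemma 5.1, $U(t,x)$ converges for $x\ne0$, as $t\uparrow T$, to a function $U_T$ with $|U_T|=A_\pm|x|^{-\beta/2}$. This function is locally square integrable, because $\beta<1$. For $\delta>0$, put
$$f_0=\chi(x/\delta)\log(\phi/U_T),$$
using a smooth branch of the logarithm on each half-line. The function $U_Te^{f_0}$ equals $\phi$ for $|x|\ge2\delta$ and is bounded by $\max(|U_T|,|\phi|)$. So it tends to $\phi$ in $L^2$ as $\delta\to0$.

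Now fix $\delta$. All derivatives of $f_0$ of positive order are bounded, and $e^{f_0}$ decays exponentially. The iterates (6.2) vanish for $|x|\le\delta$. For $t$ near $T$, all $x$-derivatives of $\mathbf a$ and $\mathbf n$ are bounded on $|x|\ge\delta$. By induction, $f_j-f_{j-1}=O(\lambda^{2j})$ together with all $x$-derivatives, with constants depending on $\delta$, $\sigma$ and $\phi$.

Hence $u_a=Ue^{f_N}$ has $\|\mathcal R\|_{H^2}=O(\lambda^{2N})$. Moreover, $\tilde u_a$ differs from $Q$ only for $|y|\ge\delta/\lambda$. In that region $\tilde u_a$, its first three derivatives and $\tilde u_a'/\tilde u_a$ tend uniformly to zero as $t\uparrow T$. So (6.1) holds for $t_0$ near $T$.

Lemma 6.1 gives a solution $u$ with $\tilde u\to Q$ locally in $H^1$, so it blows up at $T$. Since $|U|\le C_\sigma|x|^{-\beta/2}$, dominated convergence gives $u(t)\to U_Te^{f_0}$ in $L^2$. The required data are $u(t)$, with $\delta$ small and $t$ close to $T$. ∎

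## 7. Discussion

Near its maximum, (1.4) is approximately the solitary wave equation with frequency $1$ and speed $-hy_0$. Theorems 1.1 and 1.2 show that $2+hy_0\sim2-2z_0$. To leading order, the blow-up therefore selects the wave that separates the stable range from the unstable one.

Theorem 1.2 confirms the convergence to $\phi_*$ and the quadratic law for the speed predicted in [4]. In that work the parameter $h$ was fitted numerically by a power $(\sigma-1)^{3.2}$. For the profiles constructed here, the law is cubic with a logarithmic correction.

Several questions remain open. The exponent $\sigma_1$ is not explicit, and we do not obtain blow-up for every $\sigma>1$. We do not prove that the blow-up is stable. The $H^1$ distance in Theorem 1.3 tends to zero only as $\sigma\downarrow1$, so for fixed $\sigma$ we prove instability by blow-up in $L^2$ but not in $H^1$.

## Appendix A. Auxiliary Calculations

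Put $V=Y+n$. Equation (1.4) reads $Q''=-iVQ'+(1-i\beta h/2)Q$. Multiplying by $\bar Q$ and by $\bar Q'$ gives
$$(\rho a)'=|Q'|^2+\rho+V\rho v,\qquad(\rho v)'=-V\rho a-\tfrac12\beta h\rho,\qquad(|Q'|^2)'=2\rho a-\beta h\rho v.$$
Together with $\rho'=2\rho a$ and $(\rho\nu)'=2n\rho a$, these yield (2.2) and (2.3).

The first relation also gives $a'=1+v^2+Vv-a^2$. Eliminating $a^2$ by (2.1), we find
$$a'=2s^2+nv+\frac{Y\nu}2-\frac{\mathcal E}\rho=\sigma\nu v+\frac{s\Phi-\mathcal E}\rho.$$
Multiplying by $\rho^{1-\sigma}$ and using $(\rho^{1-\sigma})'=-2(\sigma-1)\rho^{1-\sigma}a$ gives (2.4).
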